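\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tO}{\widetilde{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\allowdisplaybreaks

\begin{document}

\title[Sums of Squares and Small Divisors]{On Globally Analytic
Hypoelliptic Sums of Squares and Small Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider sums of squares with nondegenerate double characteristics
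on a compact real analytic manifold of dimension three, whose Hamilton
leaves are transversal to the cotangent fibers. No symmetry is
assumed. We prove that such an operator is globally analytic
hypoelliptic if and only if its Hamilton foliation has a positive
analytic first integral, homogeneous of degree one. When the holonomy
is a circle diffeomorphism, this means that it is analytically
conjugate to a rotation. Thus the global analytic regularity of a
subelliptic operator is a small divisor problem, and the sharp
arithmetic condition is Yoccoz's condition $\mathscr{H}$.
\end{abstract}
\maketitle

\section{Introduction}

This paper gives a necessary and sufficient condition for the global
analytic hypoellipticity of a class of sums of squares in three
variables. Let $M$ be a compact real analytic manifold of dimension
three, without boundary, and let
\begin{equation}\label{eq:P}
P=\sum_{j=1}^{N}X_j^2 ,
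\end{equation}
where the $X_j$ are real vector fields with analytic coefficients.
Throughout we suppose that H\"ormander's condition \cite{h67} holds:
\begin{itemize}
\item[\textbf{(H)}] The $X_j$ and their iterated brackets span the
tangent space at each point of $M$.
\end{itemize}

\begin{definition}
$P$ is globally analytic hypoelliptic if every $u\in\mathscr{D}'(M)$
with $Pu\in C^\omega(M)$ belongs to $C^\omega(M)$.
\end{definition}

Treves \cite{tr78} and Tartakoff \cite{ta80} proved that $P$ is
locally analytic hypoelliptic where its characteristic variety is a
symplectic analytic manifold on which the principal symbol vanishes
exactly to second order. The Baouendi--Goulaouic operator
$\partial_x^2+\partial_t^2+x^2\partial_y^2$, \cite{bg}, shows that
this may fail if the manifold is not symplectic. Analytic
singularities then propagate along the Hamilton leaves, see
\cite{sj}.

Cordaro and Himonas \cite{ch94} found that the periodic version of the
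Baouendi--Goulaouic operator is nevertheless globally analytic
hypoelliptic. Further sufficient conditions are in \cite{c94},
\cite{ta96}, \cite{ch98}, \cite{chinni}, \cite{bc} and \cite{brc}.
They rely on a group action or on a product structure. Global
analyticity may also fail, as it does for certain Szeg\H{o}
projections, \cite{c96}, and for the global M\'etivier operator,
\cite{tr06}. Treves conjectured in \cite{tr06} that it holds exactly
when the leaves of his stratification have compact closure. Bove and
Chinni \cite{bc} suggested that the only obstruction is the one in
M\'etivier's operator, a leaf lying along a fiber of $T^*M$.

We determine what happens in the absence of such leaves, under the
nondegeneracy condition of Treves and Tartakoff. Our assumptions are:
\begin{itemize}
\item[\textbf{(1)}] $\Sigma=\Char(P)$ is an analytic submanifold of
$T^*M\setminus0$, whose components may have different dimensions. The
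principal symbol vanishes exactly to second order on $\Sigma$, i.e.\
the differentials of the symbols of the $X_j$ span its conormal
bundle.
\item[\textbf{(2)}] The symplectic form has constant rank on each
component of $\Sigma$. The integral manifolds of its kernel are the
Hamilton leaves.
\item[\textbf{(3)}] No nonzero vector tangent to a Hamilton leaf is
tangent to a fiber of $T^*M$.
\end{itemize}

\begin{proposition}\label{prop:geo}
The nonsymplectic components of $\Sigma$ project onto finitely many
disjoint compact analytic surfaces, and no other point of $\Sigma$
lies over these. Each such surface $S$ carries an analytic foliation
$\mathscr{F}$ by curves, the projections of the Hamilton leaves.

Moreover $S$ has an analytic tubular neighborhood $|x|\le2d$, with $x$
defined up to sign, with the following property. If $(t,y)$ are
coordinates on $S$ in which $\mathscr{F}$ is spanned by
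$Y=\partial_t+a(t,y)\partial_y$, then
\begin{equation}\label{eq:nf}
P=\sum_{i,j=1}^3A_{ij}Z_iZ_j+\sum_{i=1}^3A_iZ_i,\qquad
(Z_1,Z_2,Z_3)=(\partial_x,\,Y,\,x\partial_y),
\end{equation}
where the coefficients are analytic and $A=(A_{ij})$ is real,
symmetric and positive definite.
\end{proposition}

\begin{proof}
Let $\Gamma$ be a nonsymplectic component. It is not involutive, by
\textbf{(H)}. It is not isotropic, by \textbf{(3)}, because the radial
field is tangent to it. Hence $\dim\Gamma=3$ and the leaves are
curves. The vertical vectors in $T\Gamma$ form an isotropic space
which meets the kernel trivially, so they are radial. Thus the
projectivization of $\Gamma$ is immersed in $M$. The fibers of
$\Sigma\cup\{0\}$ are vector spaces, so their projectivizations are
connected, and those meeting $\Gamma$ must be lines. This gives the
embedded surface $S$.

Along $S$ the $X_j$ span a plane field $\mathscr{D}$. If
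$\mathscr{D}=TS$ at some point, the canonical one form would vanish on
$T\Gamma$ above that point. The radial vector would then be tangent to
a leaf, against \textbf{(3)}. So $\mathscr{D}\cap TS$ defines a
foliation $\mathscr{F}$. Choose the tubular neighborhood with
$\partial_x\in\mathscr{D}$ on $S$. Then the $X_j$ are combinations of
the $Z_i$ with analytic coefficients, and by \textbf{(1)} the matrix
of coefficients has rank three. This proves \eqref{eq:nf}. Finally, in
coordinates where $a=0$ we have $\Sigma=\{x=\xi=\tau=0\}$, and the
leaves are the $t$-lines.
\end{proof}

We write $\T=\R/\Z$.

\medskip\noindent\textbf{Example 1.}
The operator
$\partial_x^2+\partial_t^2+(\sin2\pi x)^2\partial_y^2$ on $\T^3$ is
the periodic Baouendi--Goulaouic operator of \cite{ch94}. All of its
leaves are closed.

\medskip\noindent\textbf{Example 2.}
For any real valued $a\in C^\omega(\T^2)$ the operator
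\begin{equation}\label{eq:Pa}
P_a=\partial_x^2+\big(\partial_t+a(t,y)\partial_y\big)^2
+(\sin2\pi x)^2\partial_y^2
\end{equation}
satisfies our assumptions on $\T^3$. Its holonomy is the time one map
$h_a$ of the equation $\dot y=a(t,y)$, an analytic diffeomorphism of
the circle.

\medskip
Here is our main result.

\begin{theorem}\label{th:1}
Let $P$ be as in \eqref{eq:P} and assume \textbf{(H)}, \textbf{(1)},
\textbf{(2)}, \textbf{(3)}. The following are equivalent.
\begin{itemize}
\item[\textit{i)}] $P$ is globally analytic hypoelliptic.
\item[\textit{ii)}] There is a positive analytic function on $\Sigma$,
homogeneous of degree one, which is constant on each Hamilton leaf.
\item[\textit{iii)}] On each surface $S$ of Proposition
\ref{prop:geo}, $\mathscr{F}$ is defined by a closed, nowhere
vanishing, analytic one form, determined up to sign.
\end{itemize}
\end{theorem}

Yoccoz \cite{y02} described an explicit set $\mathscr{H}$ of
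irrational numbers with the following property: $\alpha\in\mathscr{H}$
if and only if every analytic circle diffeomorphism with rotation
number $\alpha$ is analytically conjugate to a rotation. This set
contains the Diophantine numbers and is strictly contained in the set
of Brjuno numbers.

\begin{corollary}\label{cor:1}
$P_a$ is globally analytic hypoelliptic if and only if $h_a$ is
analytically conjugate to a rotation. All the operators $P_a$ with a
given rotation number $\alpha$ are globally analytic hypoelliptic if
and only if $\alpha\in\mathscr{H}$.
\end{corollary}

Arithmetic conditions have been familiar since \cite{gw} for operators
which do not satisfy \textbf{(H)}. We know of no earlier instance
among those which do. Theorem \ref{th:1} is also a converse to the
known sufficient conditions. By \textit{iii)}, global analyticity
forces the existence, on a finite cover of a neighborhood of $S$, of a
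noncharacteristic analytic vector field whose flow preserves the
module spanned by the $X_j$. We do not treat higher dimensions or
higher order vanishing.

\section{Proof of Theorem \ref{th:1}}

On the symplectic components \textit{ii)} is no restriction. Over $S$,
in coordinates where $a=0$, a function as in \textit{ii)} equals
$c_\pm(y)|\eta|$ for $\pm\eta>0$, and $\pm dy/(c_++c_-)$ is a form as
in \textit{iii)}. Conversely the form $\pm dy/c(y)$ gives the function
$c(y)|\eta|$. So \textit{ii)} and \textit{iii)} are equivalent.

The main point is that \textit{i)} implies \textit{iii)}. If
\textit{i)} holds, data of frequency $\lambda$ produce solutions of
frequency $O(\lambda)$. A nonlinearizable holonomy has resonances
arbitrarily close to the real domain. We shall see that a resonance
keeps raising the frequency of a suitable solution, which gives a
contradiction.

The letters $C$, $c$ denote positive constants which may change from
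line to line.

\subsection{The condition is sufficient.}
We use the commutator method, as in \cite{ta96} and \cite{bc}. Assume
\textit{iii)} and let $Pu$ be analytic. Then $u$ is smooth, and by
\cite{tr78}, \cite{ta80} it is analytic off the surfaces $S$. On a
finite cover of the neighborhood of $S$ we may assume that $x$, a
field $Y$ spanning $\mathscr{F}$ and the closed form $\omega$ are
globally defined.

Take an analytic field $T$ on $S$ with $\omega(T)=1$, and extend it
independently of $x$. Since $d\omega=0$, $[T,Y]$ is a multiple of $Y$.
So the flow of $T$ preserves the module spanned by
$Z=(\partial_x,Y,xT)$. By Cauchy's inequalities in the flow parameter,
$(\ad T)^jP$ is a quadratic polynomial in $Z$ whose coefficients have
$C^1$ norm at most $C^{j+1}j!$.

Put $\|v\|_Z=\|v\|_0+\sum\|Z_iv\|_0$. For $v$ supported in $|x|<d$ we
have
\[
\|v\|_Z^2\le C\big(|\langle Pv,v\rangle|+\|v\|_0^2\big),\qquad
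\|v\|_0\le\epsilon\|v\|_Z+C_\epsilon\|v\|_{-1},
\]
the second inequality being due to subellipticity. Apply these to
$v_k=T^k(\chi(x)u)$, where $\chi$ is a cutoff equal to $1$ near $0$.
Since $u$ is analytic near the support of $\chi'$, we have
$\|T^kPv_0\|_0\le C^{k+1}k!$. Moreover
$PT^k=T^kP-\sum_{j\ge1}\binom kj((\ad T)^jP)T^{k-j}$. Therefore
\[
\frac{\|v_k\|_Z}{k!}\le C^{k+1}
+\sum_{j=1}^kC^{j}\frac{\|v_{k-j}\|_Z}{(k-j)!},
\]
and by induction $\|v_k\|_Z\le C_1^{k+1}k!$. Thus
$WF_a(u)\subset\Char(T)$ near $S$. Also $WF_a(u)\subset\Sigma$, by
\cite[Theorem 8.6.1]{h1}. These two sets are disjoint, so $u$ is
analytic.

\subsection{Solutions in the complex domain.}
From now on we assume \textit{i)} and fix a surface $S$. Let
$\Omega_\epsilon$ be the Grauert tubes, a basis of Stein neighborhoods
of $M$ in its complexification, \cite{grauert}.

\begin{lemma}\label{lem:solve}
For every small $\epsilon>0$ there are $\delta,C>0$ with the following
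property. Let $\Lambda\ge2$, let $F\in C^\infty(\Omega_{2\epsilon})$
be supported in $|\re x|<d/4$, and suppose that $|F|\le e^\Lambda$ and
$|\bar\partial F|\le1$. Put $m=1+\sup_M|F|$. Then there is a
holomorphic function $u$ on $\Omega_\delta$ such that
\[
|Pu-F|\le Cm,\qquad
|u|\le C\Lambda^2m\,e^{C\Lambda\dist(\cdot,M)},
\]
and $|u|\le Cm$ at the points where $x$ is real and $d/2\le|x|\le d$.
\end{lemma}

\begin{proof}
Let $\mathscr{A}_\epsilon$ be the Banach space of bounded holomorphic
functions on $\Omega_\epsilon$. It is dense in $L^2(M)$ for small
$\epsilon$. Since $P$ and its adjoint are subelliptic, $P$ is Fredholm
in $L^2$. So there are bounded operators $\mathscr{G}$, $\Pi$ on $L^2$
with $P\mathscr{G}=I-\Pi$, the range of $\Pi$ being a finite
dimensional subspace of $\mathscr{A}_\epsilon$. By \textit{i)}, the
closed sets $\{v:\|\mathscr{G}v\|_{\mathscr{A}_{1/n}}\le n\}$ cover
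$\mathscr{A}_\epsilon$. By Baire's theorem $\mathscr{G}$ is bounded
from $\mathscr{A}_\epsilon$ to some $\mathscr{A}_\delta$.

Solving a $\bar\partial$ equation, \cite{hscv}, we find
$v\in\mathscr{A}_\epsilon$ with $|v-F|\le C$. Let $u=\mathscr{G}v$.
Then $|Pu-F|\le Cm$, $\|u\|_0\le Cm$, and $|u|\le Ce^\Lambda$ on
$\Omega_\delta$. Put $m_1=1+\sup_M|u|$. The two constants theorem
gives $|u|\le m_1e^{C\Lambda\dist(\cdot,M)}$. Hence
$|\nabla u|\le C\Lambda m_1$ on $M$, and so
$m_1\le C\Lambda^{3/2}m$. The last assertion follows, after decreasing
$\delta$, from the analytic interior estimates for $P$ in the elliptic
region $d/4<|x|<2d$.
\end{proof}

\subsection{A maximum principle.}
We work in a compact part of a chart as in \eqref{eq:nf}. The
variables $x,t$ are real and $y$ is complex. Given $(t_0,y_0)$ and
$\eta\in\C\setminus0$, consider the model operator on $\R^2$
\[
L_\eta=\sum A_{ij}(0,t_0,y_0)W_iW_j,\qquad
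W=(\partial_{x'},\,\partial_{t'},\,-i\eta x').
\]
We always suppose that $|\im y_0|\le\theta$ and
$|\arg\eta|\le\theta$, where $\theta>0$ is small and depends on the
chart. In particular $\re A(\xi,\tau,-\eta x')$ is a positive definite
quadratic form in $(\xi,\tau,x')\in\R^3$.

Let $A'=A_{11}A_{33}-A_{13}^2$ and
$\kappa=(A')^{3/4}(\det A)^{-1/2}$, evaluated at $x=0$. The function
$\kappa(t,y)$ is holomorphic, and positive for real $y$. Completing
the square, we see that
$L(\tau)=-e^{-i\tau t'}L_\eta e^{i\tau t'}$, $\tau\in\C$, acts on
functions of $x'$ as a translated harmonic oscillator plus a constant.
Its eigenvalues are simple and equal to
\begin{equation}\label{eq:eig}
\frac{\det A}{A'}\big(\tau^2+(2n+1)\kappa^2\eta\big),
\qquad n=0,1,\dots,
\end{equation}
and its first eigenfunction is a Gaussian. We put
\[
k=\re\big(\kappa(t_0,y_0)\eta^{1/2}\big).
\]
This is the rate at which the lowest mode decays along the leaf.

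\begin{lemma}\label{lem:jump}
There are $\Theta\in\mathscr{S}(\R^2)$, supported in $0\le t'\le1$,
and two distinct numbers $c_\pm$ with the following property. If
$L_\eta U=e^{-x'^2-t'^2}$ and $|U|\le Ce^{-\gamma t'}$ on $\R^2$,
where $\pm(\gamma-k)>0$, then $\int U\Theta=c_\pm$.
\end{lemma}

\begin{proof}
The transpose ${}^tL_\eta$ has the same form and the same $\kappa$. So
it annihilates a function $v$ equal to $e^{\kappa\eta^{1/2}t'}$ times
a Gaussian in $x'$. Let $\chi(t')$ be smooth, equal to $1$ for
$t'\le0$ and to $0$ for $t'\ge1$. Put
$\Theta={}^tL_\eta(\chi v)={}^tL_\eta((\chi-1)v)$. We may integrate by
parts using the first expression if $\gamma<k$, and the second if
$\gamma>k$. The two results do not depend on $U$. They differ by the
Gaussian integral $\int e^{-x'^2-t'^2}v\ne0$.
\end{proof}

Let $\mathbf p=(x_0,t_0,y_0)$ with $|x_0|\le d/2$, and let $\Phi(t,y)$
be a real $C^2$ function. Denote by $w$ the value at time $t_0$ of the
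solution of $\dot y=a(t,y)$ through $(t,y)$. In the coordinates
$(t,w)$ we have $Y=\partial_t$, and we put
\[
\eta=2i\,\partial_w\Phi(\mathbf p),\qquad\mu=|\eta|,\qquad
\gamma=-\partial_t\Phi(\mathbf p),
\]
\[
Q=\{|x-x_0|\le\mu^{-0.49},\ |t-t_0|\le\mu^{-0.49},\
|w-y_0|\le\mu^{-3/4}\}.
\]

\begin{lemma}\label{lem:max}
There is a constant $C$ such that the following holds for large $\mu$.
Suppose that on $Q$ the function $\Phi$ differs by at most $1$ from
its first order Taylor polynomial at $\mathbf p$, and that
\begin{equation}\label{eq:gap}
|\gamma|\le\tfrac32k,\qquad\big||\gamma|-k\big|\ge\vartheta k,
\qquad\text{where }\mu^{-1/200}\le\vartheta\le1 .
\end{equation}
Then every smooth $u$ on $Q$ which is holomorphic in $w$ satisfies
\[
(|u|e^{-\Phi})(\mathbf p)\le\tfrac12\sup_Q|u|e^{-\Phi}
+C\vartheta^{-2}\mu^{-1}\sup_Q|Pu|e^{-\Phi}.
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\mu\to\infty$,
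$\Phi(\mathbf p)=0$, $|u(\mathbf p)|\ge1/2$ and, on $Q$,
\[
|u|\le e^\Phi,\qquad|Pu|\le o(1)\,\vartheta^2\mu e^\Phi .
\]
Put $x'=\mu^{1/2}x$, $t'=\mu^{1/2}(t-t_0)$, $\zeta=\mu(w-y_0)$,
$\gamma'=\mu^{-1/2}\gamma$, $\hat\eta=\eta/\mu$, $R=\mu^{1/100}$ and
$U=e^{i\eta(w-y_0)}u$. Then $V=e^{\gamma't'}U$ is bounded for
$|x'-x_0'|,|t'|\le R$, $|\zeta|\le\mu^{1/4}$. The fields
$\mu^{-1/2}Z_i$ act on $U$ as
\[
\partial_{x'},\qquad\partial_{t'},\qquad
x'\big(1+O(R\mu^{-1/2})\big)(\partial_\zeta-i\hat\eta).
\]
The equation for $U$, together with $\partial_{\bar\zeta}U=0$, is an
elliptic system, so interior estimates are available. After passing to
a subsequence there are two cases.

Suppose first that $|x_0'|\to\infty$. Use
$|x_0'|(x'-x_0',t')$ as new variables. A subsequence of $U$ converges
locally uniformly to a bounded nonzero function. This is entire in
$\zeta$, hence independent of $\zeta$. It solves a constant
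coefficient equation whose symbol $A(\xi,\tau,\mp\hat\eta)$ has no
real zeros. This is impossible.

Suppose next that $x_0'$ is bounded, and let
$L'=e^{\gamma't'}L_{\hat\eta}e^{-\gamma't'}$. By \eqref{eq:eig},
\eqref{eq:gap} and the inequality $3/2<\sqrt3$, the inverse of
$L(\tau+i\gamma')$ is $O(\vartheta^{-1})$ for bounded real $\tau$. For
large real $\tau$ this operator is globally elliptic with parameter.
The Fourier transform in $t'$ therefore gives
\begin{equation}\label{eq:model}
\|v\|_{H^2}+\|x'v\|_{L^2}\le C\vartheta^{-1}\|L'v\|_{L^2},
\qquad v\in C_0^\infty(\R^2).
\end{equation}
If $c$ is small, \eqref{eq:model} remains true with the weight
$\exp(-c\vartheta(1+x'^2+t'^2)^{1/2})$ in all the norms, because the
commutators are absorbed on the left.

Interior estimates on squares of side $1/R$ show that the $H^2$ norm
of $V(\cdot,\zeta)$ on $|x'|,|t'|\le R/2$ is $O(R^3)$, for
$|\zeta|\le\mu^{1/4}/2$. At $\zeta=0$ each $\zeta$-derivative gains a
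factor $\mu^{-1/4}$, by Cauchy's inequalities. So on that square
$L'V(\cdot,0)$ is the sum of a function which is uniformly
$o(\vartheta^2)$ and a function of $L^2$ norm $O(R^6\mu^{-1/4})$.

Apply the weighted estimate to $V(\cdot,0)$ times a cutoff supported
in the square and equal to $1$ for $|x'|,|t'|\le R/4$. The weight has
$L^2$ norm $O(\vartheta^{-1})$, and $H^2(\R^2)\subset L^\infty$. Hence
\[
|u(\mathbf p)|\le C\vartheta^{-1}\big(o(\vartheta)+R^6\mu^{-1/4}
+R^6e^{-c\vartheta R/4}\big)=o(1),
\]
a contradiction.
\end{proof}

We shall use Lemma \ref{lem:max} at interior maximum points of
$|u|e^{-\Phi}$, where the first term on the right is absorbed.

\subsection{The real holonomy.}
Fix an analytic metric on $S$. Consider an embedded arc of a leaf of
$\mathscr{F}$, parametrized by arc length $t\in[t_1,t_2]$, with
$t_1<0<t_2$. Let $J(t)$ be the norm of the derivative of the holonomy
from the orthogonal trajectory at $0$ to the one at $t$.

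\begin{lemma}\label{lem:real}
There is $c_0>0$, independent of the arc, such that
\[
\max\{J(t_1),J(t_2)\}\ge c_0 .
\]
\end{lemma}

\begin{proof}
Near the arc take coordinates $(t,w)$, with $w$ constant on the leaves
and $t$ constant on their orthogonal trajectories, both being arc
length on the axes. Then $|\partial_w|=J(t)$ on the arc. Near the
origin these charts are analytic uniformly with respect to the arc,
and we may take $d$ small compared with their size. For small $s>0$
and large $\lambda$ put
\[
E(w)=e^{-i\lambda w-\lambda(w-is)^2},\qquad
F=\lambda\chi\,e^{-\lambda(x^2+t^2)}E(w),
\]
where $\chi$ is a fixed cutoff in the real parts of $(x,t,w)$, equal
to $1$ near the origin. For a fixed small $\epsilon$, Lemma
\ref{lem:solve} applies with $\Lambda=C\lambda$ and
$m\le2\lambda e^{\lambda s^2}$. We get $u$ with
\begin{equation}\label{eq:tame}
\log|u|\le\lambda s^2+C_1\lambda\dist(\cdot,M)+O(\log\lambda),
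\end{equation}
where $C_1$ depends neither on the arc nor on $s$.

Suppose the lemma false. Then we can fix an arc such that
$C_1\dist(\cdot,M)\le\frac12|\im w|$ at $t=t_1$ and at $t=t_2$, for
small $w$. Fix a small $s$ and put
\[
v=\im w+(\re w)^2,\qquad\psi(w)=v+2(v-s)^2+C_2(v-s)_+^4,
\]
\[
\mathscr{R}=\{|x|\le d,\ t_1\le t\le t_2,\ \im w\ge0,\ v\le2s\}.
\]
On $\mathscr{R}$ we have $\log|E|\le\lambda\psi$, with equality at
$w=is$. Moreover $\psi\ge2s^2+\frac12\im w$ and
$\arg(2i\partial_w\psi)=O(s^{1/2})$.

By \eqref{eq:tame} and the last assertion of Lemma \ref{lem:solve},
$|u|e^{-\lambda\psi}$ is exponentially small near $t=t_1,t_2$, near
$\im w=0$, and for $|x|\ge d/2$. The same holds near $v=2s$ if $C_2$
is large. The arc may come back to the support of $\chi$, but it then
stays away from the origin, so $F$ is exponentially small there for
small $s$. Hence on $\mathscr{R}$
\[
|Pu|\le\big(\lambda e^{-\lambda(x^2+t^2)}+e^{-c\lambda}\big)
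e^{\lambda\psi}.
\]
For $\varrho=0$ and for $\varrho=5/4$ consider the weight
\[
\Phi=\lambda\psi-\varrho\lambda^{1/2}\int_0^t
\re\big(\kappa(\tilde t,w)(2i\partial_w\psi)^{1/2}\big)\,d\tilde t .
\]
It has $\gamma/k=\varrho+o(1)$, and $|Pu|\le C\lambda e^\Phi$. If the
maximum of $|u|e^{-\Phi}$ on $\mathscr{R}$ exceeds $1$, it is attained
away from the boundary, and Lemma \ref{lem:max} applies with
$\vartheta=1/5$. So $|u|\le Ce^\Phi$ on $\mathscr{R}$, for both values
of $\varrho$.

It follows that the functions
$(u/E)(\lambda^{-1/2}x',\lambda^{-1/2}t',is+\lambda^{-1/2}\zeta)$ are
locally bounded as $\lambda\to\infty$. They are holomorphic in
$\zeta$, and $\lambda^{-1}\partial_w=\lambda^{-1/2}\partial_\zeta$.
Hence a weak limit $U$ at $\zeta=0$ solves $L_1U=e^{-x'^2-t'^2}$. It
satisfies both $|U|\le C$ and $|U|\le Ce^{-5kt'/4}$, which contradicts
Lemma \ref{lem:jump}.
\end{proof}

We now use the classical description of foliations of compact
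surfaces, see \cite{hh}. Suppose that $\mathscr{F}$ has a closed leaf.
Then any nonclosed leaf spirals towards closed leaves at both ends.
The successive images of a fundamental interval under the return map
are disjoint. By bounded distortion, $J$ tends to $0$ along a sequence
of times at each end, against Lemma \ref{lem:real}. So all leaves are
closed, and on a finite regular cover $\mathscr{F}$ is an analytic
fibration over a circle. Pull back the length density of that circle
and average it over the covering group. This gives \textit{iii)}.

Suppose that there is no closed leaf. Then $S$ is a torus, and there
are coordinates $(t,y)\in\T^2$ in which $\mathscr{F}$ is spanned by
$\partial_t+a(t,y)\partial_y$. They can be taken analytic, by
approximation. Let $h_t$ be the solution map of $\dot y=a(t,y)$ from
time $0$ to time $t$, and let $h=h_1$. The rotation number $\alpha$ of
$h$ is irrational.

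By Denjoy's inequality, \cite{herman}, $\log(h^{q_n})'$ is bounded
uniformly in $n$, where $p_n/q_n$ are the convergents of $\alpha$.
Apply Lemma \ref{lem:real} to an orbit running from time $0$ to time
$\pm q_n$, with the origin of the arc at an intermediate time $j$. We
get $(h^j)'\le C$ for every $j\in\Z$. Passing to inverses,
\begin{equation}\label{eq:bdd}
C^{-1}\le(h^j)'\le C\quad\text{on }\R,\qquad j\in\Z .
\end{equation}
It remains to prove that $h$ is analytically conjugate to a rotation.
The invariant analytic one form on $\{t=0\}$ then extends along the
leaves and gives \textit{iii)}.

\subsection{Resonances.}
Write $B_\sigma=\{z\in\C:|\im z|<\sigma\}$. In the next definition the
index of the sequence is omitted, and all the estimates are uniform.

\begin{definition}\label{def:res}
A resonant sequence for $h$ is a sequence of data
$(p/q,\sigma,\varphi,z_*,r)$, with $p,q$ coprime and $q\to\infty$,
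such that:
\begin{itemize}
\item[\textbf{(R1)}] $\frac12q^{-0.51}\le\sigma=o(1)$. The map
$\varphi$ is holomorphic on $B_\sigma$ and real on $\R$. It satisfies
$\varphi(z+1)=\varphi(z)+1$, $C^{-1}\le|\varphi'|\le C$ and
$\arg\varphi'=o(1)$.
\item[\textbf{(R2)}] The map $f=\varphi^{-1}\circ h\circ\varphi$
extends to $B_\sigma$ as $f(z)=z+p/q+b(z)$, where $qb'=o(1)$ and
$b(z+j/q)=(1+o(1))b(z)$ for $j\in\Z$.
\item[\textbf{(R3)}] $0<r\le1/q$, and $s_*=\im z_*$ lies in
$[\sigma/2,\sigma-\ell]$, where $\ell=\sigma/\log^2q$. Moreover
$0<|b(z_*)|\le C\exp(-r^{-0.4})$, and
\[
|b(z)|\le C|b(z_*)|e^{(\im z-s_*)/r}\quad\text{if }
|\im z-s_*|\le q^{0.1}r .
\]
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:dyn}
Let $h$ be an analytic circle diffeomorphism with irrational rotation
number, satisfying \eqref{eq:bdd}. If $h$ is not analytically
conjugate to a rotation, it has a resonant sequence.
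\end{proposition}

The proof is in the Appendix. To finish the proof of Theorem
\ref{th:1} we assume that a resonant sequence exists and derive a
contradiction.

By \textbf{(R2)} and induction on $j$, for
$|\im z-s_*|\le q^{0.1}r/2$ we have
\begin{equation}\label{eq:iter}
f^j(z)=z+jp/q+(1+o(1))\,j\,b(z),\qquad0\le j\le q .
\end{equation}
Next suppose that $|\im z_1-s_*|\le2r\sqrt{\log q}$ and
$|b(z_1)|\ge q^{-0.01}|b(z_*)|$. By \textbf{(R3)}, the function
$e^{i\zeta}b(z_1+r\zeta)/b(z_1)$ is $O(q^{0.02})$ for
$|\zeta|\le q^{0.1}/2$. Cauchy's inequalities give
\begin{equation}\label{eq:exp}
b(z_1+r\zeta)/b(z_1)\longrightarrow e^{-i\zeta}
\quad\text{locally uniformly in }\C .
\end{equation}
In particular, moving $z_*$ horizontally by at most $2\pi r$, we may
assume that $b(z_*+r\zeta)=-i|b(z_*)|(e^{-i\zeta}+o(1))$.

We use the coordinates $(x,t,z)$ defined by $y=h_t(\varphi(z))$. Then
$Y=\partial_t$, and up to the sign of $x$ the points $(x,t+1,z)$ and
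$(x,t,f(z))$ coincide. Let $J=\partial y/\partial z$. For
$-1\le t\le q+1$ and $z$ as in \eqref{eq:iter}, \textbf{(R1)} and
\textbf{(R2)} give $C^{-1}\le|J|\le C$ and $\arg J=o(1)$. Put
\[
K(t,z)=\int_0^t\re\big(\kappa J^{-1/2}\big)\,d\tilde t,\qquad
g=f^q-p .
\]
Then $C^{-1}\le\partial_tK\le C$. Choose $\lambda\in2\pi\Z$ with
\begin{equation}\label{eq:lambda}
\lambda^{1/2}q\,|b(z_*)|=(1+o(1))K(q,z_*).
\end{equation}
At this frequency the displacement $g-\id$ at $z_*$ balances the decay
of the lowest mode. The ratio of the two effects is
\[
\varrho(z)=-\lambda^{1/2}\,\frac{\im(g(z)-z)}{K(q,z)} .
\]
The function $K(q,\cdot)$ is positive and harmonic on the disc of
radius $q^{0.1}r/2$ about $z_*$. So by Harnack's inequality
\begin{equation}\label{eq:rho}
\varrho(z_*+r\zeta)\longrightarrow\re e^{-i\zeta}
\quad\text{locally in }C^1 .
\end{equation}
By \textbf{(R3)} and \eqref{eq:lambda},
$q\le1/r\le(\log\lambda)^3$. We write $\tO$ for a bound which holds up
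to a power of $\log\lambda$. Thus $q$, $1/r$ and $1/\ell$ are
$\tO(1)$, and $b=\tO(\lambda^{-1/2})$ for
$|\im z-s_*|\le r\log q$.

\subsection{A solution attached to a resonance.}
Let
\[
E(z)=\exp\big(-i\lambda z+\lambda^{3/4}\cos2\pi(z-z_*)\big).
\]
We first approximate $E\circ\varphi^{-1}$ by a function which is
holomorphic in a fixed strip. The sets $O_s=\varphi(B_s)/\Z$ are
bounded by graphs with small Lipschitz constant. Let $V$ be the
continuous function on $\C/\Z$ which vanishes on $O_{\sigma-\ell/3}$,
is harmonic off its closure, and differs from $|\im y|$ by a bounded
function. Then $V$ is subharmonic and
$|\im y|-C\sigma\le V\le|\im y|$. Harnack's inequality along vertical
segments gives $V\ge c\sigma(\ell/\sigma)^C$ outside
$O_{\sigma-\ell/4}$.

Take $\Lambda=\lambda(\log q)^{C}$, with $C$ so large that
$\Lambda V\ge3\lambda\sigma$ there. Note that
$|E|\le e^{2\lambda\sigma}$ on $B_\sigma$. Cut off
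$E\circ\varphi^{-1}$ in $O_\sigma\setminus O_{\sigma-\ell/4}$, and
correct it on $|\im y|<1$ by H\"ormander's $L^2$ theorem for
$\bar\partial$, \cite{hscv}, with the weight
$2\Lambda V+(\im y)^2$. We obtain a periodic holomorphic function $G$
with
\[
|G|\le e^{2\Lambda}\ \text{ on }B_{1/2},\qquad
|G\circ\varphi-E|\le1\ \text{ on }B_{\sigma-\ell/2}.
\]

Now apply Lemma \ref{lem:solve} to
\[
F=\lambda\chi\exp\big(-\lambda(x^2+t^2)-C_1\Lambda(x^4+t^4)\big)\,
G(h_t^{-1}(y)).
\]
Here $\chi$ is a fixed cutoff in $(\re x,\re t)$, even in $\re x$ and
equal to $1$ near the origin. If $\epsilon$ is small and $C_1$ is
large, then $|\bar\partial F|\le1$ and $|F|\le e^{C\Lambda}$ on
$\Omega_{2\epsilon}$. Also $\log m=O(\lambda^{3/4})$. Since
$\sigma\to0$, all the points considered below lie in $\Omega_\delta$.
For real $x,t$ with $|x|\le d$, and $z\in B_{\sigma-\ell/2}$, we get
\begin{align}
&\log|u|\le C\lambda^{3/4}+C\Lambda|\im z|,&&0\le t\le1,
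\label{eq:u1}\\
&\log|u|\le C\lambda^{3/4},&&0\le t\le1,\ |x|\ge d/2,\label{eq:u2}\\
&Pu=\lambda\chi e^{-\lambda(x^2+t^2)-C_1\Lambda(x^4+t^4)}E(z)
+O(e^{C\lambda^{3/4}}),&&|t|\le1/2.\label{eq:u3}
\end{align}
All the weights used below are at least $\lambda\sigma/4$, which is
much larger than $\lambda^{3/4}$. So the remainder in \eqref{eq:u3} is
negligible, and by \eqref{eq:u2} the maximum points we consider have
$|x|\le d/2$.

The next lemma shows that near the resonance $u$ is exponentially
larger than $Pu$. Let $D_\rho=\{|z-z_*|\le\rho r\}$ and, for
$\rho\le1/4$,
\[
\mathcal{M}(\rho)=\lambda^{4/5}+\sup\big\{\log^+|u/E|:\
|x|\le d,\ 0\le t\le q,\ z\in D_\rho\big\}.
\]

\begin{lemma}\label{lem:gain}
There is $c>0$ such that $\mathcal{M}(1/4)\ge c\lambda r$ for large
$q$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal{M}(1/4)=o(\lambda r)$ along a subsequence.

\smallskip\noindent\textit{Step 1: a bound off the curve
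$\varrho=1$.}
Fix $\rho\le1/4$ and put
$\epsilon=\mathcal{M}(\rho)/(\lambda r)$, so that
$\lambda^{-1/5}\le\epsilon=o(1)$. Let $z_1$ and $\vartheta$ satisfy
\[
\epsilon^{1/50}\le\vartheta\le|\varrho(z_1)-1|,\qquad
D=\{|z-z_1|\le\vartheta r/10\}\subset D_\rho .
\]
We claim that, for $|x|\le d$ and $-\lambda^{-2/5}\le t\le q$,
\begin{equation}\label{eq:off}
|u(x,t,z_1)|\le C\vartheta^{-2}|E(z_1)|
\exp\big(-(\varrho(z_1)+o(1))\lambda^{1/2}K(t,z_1)\big).
\end{equation}
To prove this, put
\[
\psi=\log|E|+1000\,\mathcal{M}(\rho)
\frac{|z-z_1|^2}{(\vartheta r)^2},\qquad
\Phi=\psi+\frac{K(t,z)}{K(q,z)}\,(\psi\circ g-\psi).
\]
Since $\epsilon/\vartheta$ and $\lambda^{-1/4}$ are $o(\vartheta)$, we
have $2i\partial_z\psi=\lambda(1+o(\vartheta))$ near $D$. The second
and third derivatives of $\psi$ are $\tO(\lambda)$. Hence
$\psi\circ g-\psi$ and its first two derivatives are
$\tO(\lambda^{1/2})$, and
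\[
\psi\circ g-\psi=-\lambda^{1/2}K(q,z)(\varrho(z)+o(\vartheta)).
\]
The weight $\Phi$ therefore has
\[
\eta=\lambda J^{-1}(1+o(\vartheta)),\qquad
\gamma/k=\varrho(z)+o(\vartheta).
\]
By \eqref{eq:rho}, on $D$ we have $0.7\le\varrho\le1.3$ and
$|\varrho-1|\ge4\vartheta/5$. So $\Phi$ satisfies the hypotheses of
Lemma \ref{lem:max}, with $\vartheta/2$ in place of $\vartheta$.

The points $(t+q,z)$ and $(t,g(z))$ coincide, and $\Phi$ almost
respects this identification. Indeed $\Phi(t+q,z)-\Phi(t,g(z))$
vanishes at $t=0$. Its $t$-derivative is $\tO(1)$, because
$J(t+q,z)=J(t,g(z))g'(z)$ and both $g-\id$ and $g'-1$ are
$\tO(\lambda^{-1/2})$. So the difference is $o(1)$ for
$|t|\le\lambda^{-2/5}$, and $t=0$, $t=q$ need not be treated as
boundaries.

We next check that $|Pu|\le C\lambda e^\Phi$ for $0\le t\le q$,
$z\in D$. Near $t=0$ and $t=q$ this follows from \eqref{eq:u3}, since
$\psi\ge\log|E|$ and $|\partial_t\Phi|\le C\lambda^{1/2}$. Near an
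integer $0<j<q$ we use \eqref{eq:iter}, $|z-z_*|\le1/(4q)$ and
$\dist(jp/q,\Z)\ge1/q$. They give
\[
\log|E(f^j(z))|-\log|E(z)|\le\tO(\lambda^{1/2})-c\lambda^{3/4}q^{-2},
\]
which suffices because $\Phi-\psi=\tO(\lambda^{1/2})$.

Finally, by the definition of $\mathcal{M}$, $|u|\le e^\Phi$ at the
points of $D$ where $|z-z_1|\ge\vartheta r/20$. If the maximum of
$|u|e^{-\Phi}$ exceeds $1$, we can thus apply Lemma \ref{lem:max} at a
maximum point. We obtain $|u|\le C\vartheta^{-2}e^\Phi$, and
\eqref{eq:off} follows.

\smallskip\noindent\textit{Step 2: a bound across the curve.}
We iterate the mean value inequality, in the spirit of \cite{domar}.
Take $\vartheta=\epsilon^{1/50}$. By \eqref{eq:rho}, the set
$|\varrho-1|<\vartheta$ fills a fraction $O(\vartheta^{1/2})$ of any
disc of radius $\vartheta^{1/2}r$ in $D_{1/4}$. Since $\log|u/E|$ is
subharmonic in $z$, \eqref{eq:off} yields
\[
\mathcal{M}(\rho-2\vartheta^{1/2})\le2\lambda^{4/5}
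+C\vartheta^{1/2}\mathcal{M}(\rho).
\]
Iterate this, starting from $\rho=1/4$. As long as
$\mathcal{M}\ge8\lambda^{4/5}$, each step at least halves
$\mathcal{M}$. So the losses in $\rho$ decrease geometrically, and
their sum is $o(1)$. Hence $\mathcal{M}(1/5)\le8\lambda^{4/5}$.

Now \eqref{eq:off} holds with $\vartheta=|\varrho(z_1)-1|$ at every
$z_1\in D_{1/6}$ where this number is at least $\lambda^{-1/300}$. Put
\[
U(x',t',\zeta)=(u/E)(\lambda^{-1/2}x',\lambda^{-1/2}t',z_*+r\zeta),
\]
and let $t'$ vary in a bounded interval. For $|\zeta|\le1/6$ we have
$\log|U|\le C\lambda^{4/5}$. Off a set of area $O(\lambda^{-1/300})$
we also have $\log|U|\le C-2\log|\varrho-1|$, and the right hand side
is bounded in $L^1$. The mean value inequality on discs of radius
$10^{-5}$ therefore turns an upper bound $B$ for $\log|U|$ into
$C+C\lambda^{-1/300}B$. After $240$ steps we find that $U$ is bounded
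for $|\zeta|\le1/7$, uniformly in $x'$.

\smallskip\noindent\textit{Step 3: the limit.}
Along a subsequence, $\varphi(z_*)$ tends to a real point modulo $1$
and $1/\varphi'(z_*)$ tends to some $\eta>0$. We may also assume that
$U$ tends weakly to a function $U_\infty$, holomorphic in
$|\zeta|<1/7$. Since
$\lambda^{-1}\partial_z=(\lambda r)^{-1}\partial_\zeta$ and
$\Lambda=o(\lambda^2)$, \eqref{eq:u3} gives
$L_\eta U_\infty=e^{-x'^2-t'^2}$ for every $\zeta$. If
$\re e^{-i\zeta}\ne1$, then \eqref{eq:off} gives
\[
|U_\infty|\le C_\zeta\exp(-kt'\re e^{-i\zeta}).
\]
By Lemma \ref{lem:jump}, the holomorphic function
$\zeta\mapsto\int U_\infty\Theta$ equals $c_+$ on one nonempty open
subset of the disc and $c_-$ on another. This is absurd.
\end{proof}

\subsection{End of the proof.}
For $0\le s<\sigma-\ell/2$ put
\[
\mathcal{N}(s)=\sup\{\log|u(x,t,z)|:\ |x|\le d,\ 0\le t\le1,\
\im z=s\}.
\]
This function is convex, by the three lines theorem. Its slope plays
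the role of the frequency of $u$.

\smallskip\noindent\textit{A height where the slope is almost
constant.}
By Lemma \ref{lem:gain} and \eqref{eq:iter} there is $s_1$ with
$|s_1-s_*|\le r$ and $\mathcal{N}(s_1)\ge\lambda s_1+c\lambda r$. On
the other hand $\mathcal{N}(0)\le C\lambda^{3/4}$. So for $s\ge s_1$
the slope of $\mathcal{N}$ is at least $\lambda$, and
$\mathcal{N}(s)\ge\lambda s+c\lambda r$. By \eqref{eq:u1} and
convexity, on $[s_1,s_*+\ell/4]$ the slope is at most
$C\Lambda\sigma/\ell\le\lambda(\log q)^C$.

Divide $[s_1,s_1+r\sqrt{\log q}]$ into $\lfloor(\log q)^{1/4}\rfloor$
equal intervals. The logarithm of the slope increases by
$O(\log\log q)$ in all, hence by $o(1)$ on one of these intervals. Let
$s_2$ be its midpoint and $\lambda_1$ the right derivative of
$\mathcal{N}$ there. Then $\lambda\le\lambda_1\le\lambda(\log q)^C$
and
\begin{equation}\label{eq:affine}
\mathcal{N}(s_2+r\tau)=\mathcal{N}(s_2)+\lambda_1r(\tau+o(1))
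\quad\text{locally uniformly in }\tau\in\R .
\end{equation}
Taking $\tau=-1$ we get
$\mathcal{N}(s_2)-\lambda s_2\ge c\lambda r+(\lambda_1-\lambda)r
-o(\lambda_1r)\ge c'\lambda_1r$. By \eqref{eq:u3}, therefore,
\begin{equation}\label{eq:negl}
\log|Pu|\le\mathcal{N}(s_2)-c\lambda_1r\quad\text{if }
0\le t\le1,\ \im z=s_2+o(r).
\end{equation}

\smallskip\noindent\textit{The solution is largest at a point where
$b$ is not small.}
Let $\chi_1(t)$ be smooth, equal to $0$ for $t\le1/3$ and to $1$ for
$t\ge2/3$. With $v=\im z-s_2$, put
\[
\psi=\mathcal{N}(s_2)+\lambda_1v+\lambda_1v^2/r,\qquad
\Phi=\psi+\chi_1(t)(\psi\circ f-\psi).
\]
This weight respects the identification of $(t+1,z)$ with $(t,f(z))$
near $t=0$, and $\Phi-\psi=\tO(\lambda^{1/2})$. By \eqref{eq:affine},
the maximum of $\log|u|-\Phi$ over $|x|\le d$, $0\le t\le1$,
$|v|\le r/4$ is $o(\lambda_1r)$. It is attained at a point
$(x_2,t_2,z_2)$ with
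\begin{equation}\label{eq:z2}
\im z_2=s_2+o(r),\qquad
\log|u(x_2,t_2,z_2)|=\mathcal{N}(s_2)+o(\lambda_1r).
\end{equation}
At this point $\eta=\lambda_1J^{-1}(1+o(1))$ and
$|\gamma|\le C\lambda_1|b(z_2)|$. If we had $|\gamma|\le k/2$, Lemma
\ref{lem:max} and \eqref{eq:negl} would give $1\le\frac12+o(1)$. Hence
\[
|b(z_2)|\ge c\lambda_1^{-1/2}\ge|b(z_*)|(\log q)^{-C},
\]
and \eqref{eq:exp} holds at $z_2$. A horizontal translation of $z_2$
by at most $2\pi r$ now gives a point $z_3$ with
\begin{equation}\label{eq:z3}
b(z_3+r\zeta)=|b(z_2)|\,(e^{-i\zeta}+o(1)).
\end{equation}
Consider the subharmonic functions
\begin{equation}\label{eq:sub}
\zeta\longmapsto\frac{\log|u(x_2,t_2,z_3+r\zeta)|-\mathcal{N}(s_2)}
{\lambda_1r}-\im\zeta .
\end{equation}
By \eqref{eq:affine} they are at most $o(1)$ on compact sets. By
\eqref{eq:z2} they are $o(1)$ at a bounded sequence of points. The
mean value inequality shows that they tend to $0$ in
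$L^1_{\mathrm{loc}}(\C)$.

\smallskip\noindent\textit{The orbit of $z_3$ bends towards the real
axis.}
Write $z=z_3+r\zeta$ and $t=\tau r/|b(z_2)|$, with
$|\zeta|,|\tau|\le1/4$, and let $j=\lfloor t\rfloor$. By \textbf{(R2)}
and \eqref{eq:z3}, the points $(f^j(z)-jp/q-z_3)/r$ follow Euler's
scheme for $d\zeta/d\tau=e^{-i\zeta}$, with step and relative error
tending to $0$. They therefore converge uniformly, together with their
$\zeta$-derivatives, to the solution $-i\log(e^{i\zeta}+i\tau)$.

Consider the weight
\[
\Phi=\mathcal{N}(s_2)+\lambda_1r(\im\zeta+|\zeta|^2),
\]
which is constant along the leaves. Since
$\log|u(x,t,z)|\le\mathcal{N}(\im f^j(z))$, \eqref{eq:affine} gives
\[
\frac{\log|u|-\Phi}{\lambda_1r}\le
-\log|e^{i\zeta}+i\tau|-\im\zeta-|\zeta|^2+o(1).
\]
Now $|e^{i\zeta}+i\tau|\ge e^{-\im\zeta}\cos\re\zeta$, and
$|1+i\tau|>1$ for $\tau\neq0$. So the limit of the right hand side
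vanishes at $(\tau,\zeta)=(0,0)$ and is negative elsewhere. By the
convergence of \eqref{eq:sub}, the maximum of the left hand side is at
least $-o(1)$. Hence this maximum is $o(1)$, and it is attained at
points with $(\tau,\zeta)\to(0,0)$.

At these points $\im f^j(z)=s_2+o(r)$ and $(f^j)'(z)\to1$. Thus
$|\eta|$ is comparable to $\lambda_1$, $\arg\eta\to0$ and $\gamma=0$.
Lemma \ref{lem:max} and \eqref{eq:negl} give $1\le\frac12+o(1)$, which
is absurd.

So $h$ has no resonant sequence. By Proposition \ref{prop:dyn} it is
analytically conjugate to a rotation, and Theorem \ref{th:1} is
proved. \qed

\section{Further remarks on Example 2}

\begin{proof}[Proof of Corollary \ref{cor:1}]
For $P_a$, condition \textit{iii)} says that $h_a$ preserves a
positive analytic density. This is equivalent to being analytically
conjugate to a rotation.

The second assertion follows from Yoccoz's theorem, once we know that
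every orientation preserving analytic circle diffeomorphism is
analytically conjugate to some $h_a$. Its mapping torus is an analytic
surface with a smooth trivialization $(t,y)$ over the circle. By
\cite{grauert} we may approximate $y$ in $C^1$ by an analytic map. In
the new coordinates the suspension field is
$\partial_t+a\partial_y$, with $a$ analytic.
\end{proof}

For an elementary instance take $a=\beta+\sin2\pi y$, with
$\beta\in\R$. If $|\beta|>1$, then $h_a$ preserves $dy/|a|$. If
$|\beta|\le1$, it has a fixed point and is not the identity. So $P_a$
is globally analytic hypoelliptic exactly when $|\beta|>1$, although
no leaf is ever tangent to a fiber.

We also compare the theorem with the conjecture in \cite{tr06}. By
\textit{ii)}, if an operator of our class is globally analytic
hypoelliptic, its Hamilton leaves have compact closure in
$T^*M\setminus0$. For $P_a$ the product $\eta\,h_t'$ is constant on
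the leaves, so they have compact closure as soon as $h_a$ is $C^1$
conjugate to a rotation. There are analytic diffeomorphisms with
irrational rotation number whose conjugacy is $C^1$ but not analytic,
see \cite[\S12.6]{kh}. Hence, in our class, compactness of the leaf
closures is necessary but not sufficient.

\appendix
\section{Appendix}

We prove Proposition \ref{prop:dyn}. The tools are classical: the
Schwarzian estimate of \cite{y84}, averaging as in \cite{herman},
Arnold's iteration \cite{arnold}, and the Wiman--Valiron choice of a
radius, see \cite{hayman}. We write $\|\cdot\|_s$ for the supremum on
$B_s$.

Let $\beta_n=q_n\alpha-p_n$. Recall that $|\beta_n|\le1/q_{n+1}$, that
$\dist(j\alpha,\Z)\ge1/(2q_{n+1})$ for $0<|j|<q_{n+1}$, and that $q_n$
grows at least geometrically. For a lift $f$ of a circle map we have
\begin{equation}\label{eq:av}
H\circ f=H+\frac pq+\frac{f^q-\id-p}{q},\qquad\text{where }
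H=\frac1q\sum_{j=0}^{q-1}\Big(f^j-\frac{jp}q\Big).
\end{equation}
Take $f=h$ and $p/q=p_n/q_n$. By \eqref{eq:bdd}, a limit of these
averages is a bi-Lipschitz conjugacy of $h$ to the rotation. Hence
$|h^{q_n}-\id-p_n|\le C|\beta_n|$ on $\R$. The same holds for any
conjugate of $h$ by a map with controlled bi-Lipschitz constant.

Fix a large $n_0$ and put, for $n\ge n_0$,
\[
\bar\sigma=q_{n_0}^{-0.51},\qquad
\ell_n=\frac{\bar\sigma}{\log^2q_n}\ge q_n^{-0.52},\qquad
\sigma_n=\bar\sigma-10\sum_{n_0\le j<n}\ell_j\ge\tfrac34\bar\sigma .
\]
We try to construct holomorphic maps $\varphi_n$ on $B_{\sigma_n}$,
real on $\R$ and commuting with the unit translation, such that
$f_n=\varphi_n^{-1}\circ h\circ\varphi_n$ satisfies
\begin{equation}\label{eq:ind}
\|f_n-\id-\alpha\|_{\sigma_n}\le C_0q_n^{-2}.
\end{equation}
The constants below, including $C_0\ge1$, depend neither on $n_0$ nor
on $n$.

\smallskip\noindent\textit{The first step.}
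Let $p/q=p_{n_0}/q_{n_0}$ and $0\le j\le q$. The function
$N_j=(h^j)''/(h^j)'$ satisfies
\[
N_j'-\tfrac12N_j^2=\mathcal{S}h^j
=\sum_{i<j}(\mathcal{S}h\circ h^i)\,((h^i)')^2,
\]
where $\mathcal{S}$ is the Schwarzian derivative. On $\R$ the right
hand side is $O(q)$. Evaluating at the extrema of $N_j$, we get
$|N_j|\le Cq^{1/2}$ on $\R$.

We extend this to $B_{cq^{-1/2}}$ by induction on $j$. Suppose that
the $(h^i)'$, $i<j$, are bounded there by twice the constant in
\eqref{eq:bdd}. Then $h^j$ is defined on that strip and
$\mathcal{S}h^j=O(q)$. For small $c$, integration of the Riccati
equation along vertical segments gives $|N_j|\le2Cq^{1/2}$, and hence
\[
\big|\log\big((h^j)'(y)/(h^j)'(\re y)\big)\big|\le2Cq^{1/2}|\im y| .
\]
This closes the induction.

It follows that on $B_{C\bar\sigma}$ the average $H$ has
$C^{-1}\le|H'|\le C$ and $\arg H'=O(q^{-0.01})$. By the three lines
theorem, $h^q-\id-p=O(1/q)$ there. So by \eqref{eq:av} the map
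$\varphi_{n_0}=H^{-1}$ gives \eqref{eq:ind} for $n=n_0$.

\smallskip\noindent\textit{The alternative.}
Assume \eqref{eq:ind}. Write $p,q,\beta,\ell,s$ for
$p_n,q_n,\beta_n,\ell_n,\sigma_n$, and $q'=q_{n+1}$. Then
$\|f_n'-1\|_{s-\ell}\le Cq^{-1.48}$, and $q$ iterations of $f_n$ move
imaginary parts by $O(1/q)=o(\ell)$. The average $H$ of $f_n$ has
$H-\id=O(1/q)$ and $H'=1+O(q^{-0.48})$ on $B_{s-2\ell}$. By
\eqref{eq:av},
\[
f=H\circ f_n\circ H^{-1}=\id+p/q+b,\qquad
q\,b\circ H=\Delta:=f_n^q-\id-p .
\]
Since $\Delta\circ f_n=f_n\circ(\id+\Delta)-f_n$, on $B_{s-3\ell}$ we
have
\[
b'=O(q^{-1.48}),\qquad b\circ f=(1+O(q^{-1.48}))\,b .
\]
So on $B_{s-4\ell}$, for $0\le j\le q$, we have
$b\circ f^j=(1+O(q^{-0.48}))b$ and
$|f^j(z)-z-jp/q|\le2q|b(z)|$. Together with the bound for $b'$, this
gives
\begin{equation}\label{eq:per}
b(z+j/q)=(1+O(q^{-0.48}))\,b(z),\qquad z\in B_{s-4\ell},\ j\in\Z .
\end{equation}
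Let $b_0$ be the mean of these $q$ translates. It has period $1/q$,
and $b=(1+O(q^{-0.48}))b_0$. Its mean value $\hat b_0$ on $\R$ is
$O(|\beta|/q)$. By Fourier series,
\begin{equation}\label{eq:four}
\|b_0-\hat b_0\|_{s'-\ell}\le Ce^{-2\pi q\ell}\|b_0\|_{s'},\qquad
\ell<s'\le s-4\ell .
\end{equation}

\smallskip\noindent\textit{First case:
$\|b_0\|_{s-8\ell}\le|\beta|$.}
Since $f$ has rotation number $\alpha$, we have $b=\beta/q$ at some
real point. By \eqref{eq:per} and \eqref{eq:four},
\[
\|f-\id-\alpha\|_{s-9\ell}=\|b-\beta/q\|_{s-9\ell}
\le Cq^{-1.48}|\beta|\le q^{-1.4}/q' .
\]
We improve this bound by iteration. Suppose that $f=\id+\alpha+v$,
with $\|v\|_{s'}\le\epsilon/q'$ and $1/q'\le\epsilon\le q^{-1.4}$. Put
$\delta=\epsilon^{0.4}$. Let $w$ be the trigonometric polynomial with
mean zero such that $w(\cdot+\alpha)-w$ is the part of $v$ with
frequencies $0<|j|<q'$. On $B_{s'-\delta/2}$ we have
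$|w|\le C\epsilon/\delta=o(\delta)$ and $|w'|\le C\epsilon^{0.2}$.

Conjugate $f$ by $\id-w$. On $B_{s'-\delta}$ the new perturbation is a
constant plus a function bounded by
\[
C\big(\epsilon^{0.2}+\delta^{-1}e^{-q'\delta}\big)\,\epsilon/q' .
\]
The constant obeys the same bound, because the perturbation vanishes
at a real point. As $q'\delta\ge\epsilon^{-0.6}$, we have replaced
$\epsilon$ by $\epsilon^{1.1}$.

Starting from $\epsilon=q^{-1.4}$, repeat this until $\epsilon<1/q'$.
The total loss of width is $O(q^{-0.56})\le\ell$. We obtain
\eqref{eq:ind} for $n+1$. The map $\varphi_{n+1}$ is $\varphi_n$
composed with a map whose derivative is $1+O(q^{-0.28})$. The product
of these factors over $n\ge n_0$ tends to $1$ as $n_0\to\infty$.

\smallskip\noindent\textit{Second case:
$\|b_0\|_{s-8\ell}>|\beta|$.}
The function $\mathcal{L}(s')=\log\|b_0\|_{s'}$ is convex and
negative. By \eqref{eq:four},
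$\mathcal{L}(s-7\ell)-\mathcal{L}(s-8\ell)\ge2\pi q\ell-C$. So its
right derivative $\nu$ is at least $q$ on $[s-7\ell,s-4\ell)$.

Let $R=q^{0.1}$ and $\nu_j=q(1+1/R)^j$ for $j\ge0$. For each $j$,
remove the interval of radius $2R/\nu_j$ about the point where $\nu$
first reaches $\nu_j$, if there is one. The total length removed is
$O(R^2/q)=o(\ell)$. Choose $s_*\in[s-6\ell,s-5\ell]$ outside these
intervals, and put $r=1/\nu(s_*)$. Within distance $Rr$ of $s_*$ the
function $\nu$ varies by a factor at most $1+1/R$. Hence
\[
\mathcal{L}(s_*+r\tau)\le\mathcal{L}(s_*)+\tau+1,\qquad|\tau|\le R .
\]
By convexity, also $\mathcal{L}(s_*)\le-\ell/r\le-r^{-0.48}$.

Let $z_*$ be a maximum point of $|b_0|$ on $\im z=s_*$. Put
$\sigma=s-4\ell$ and $\varphi=\varphi_n\circ H^{-1}$. These data
satisfy \textbf{(R1)}--\textbf{(R3)}, with error terms which tend to
$0$ as $n_0\to\infty$.

\smallskip\noindent\textit{Conclusion.}
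Suppose that, for some large $n_0$, the second case never occurs. Then
the $\varphi_n$ form a normal family on $B_{\bar\sigma/2}$, with
derivatives bounded away from $0$. By \eqref{eq:ind}, a limit
conjugates $h$ analytically to the rotation by $\alpha$. If there is
no such conjugacy, the second case therefore occurs for every large
$n_0$. Its first occurrences form a resonant sequence. \qed

\end{document}
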